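\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title[Smoothness of Measurable Reductions]{Smoothness of Measurable Reductions of Cocycles Over Anosov Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
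\begin{abstract}
We determine the measurable algebraic structures preserved by a $C^\infty$ linear cocycle over a transitive Anosov diffeomorphism, with no fiber bunching assumption. If the cocycle has a single Lyapunov exponent, then every such structure, including Zimmer's amenable reduction, is smooth on an open dense invariant set. In general, the only additional structure is the Oseledets splitting. It follows that a cocycle whose smooth algebraic hull contains $\SL(d,\R)$ has simple Lyapunov spectrum for every equilibrium state, and that measurably cohomologous cocycles have smoothly cohomologous semisimplifications on an open dense set.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes all measurable algebraic structures that a smooth linear cocycle over an Anosov diffeomorphism can preserve. They have only two sources: structures that are smooth on an open dense set, and the Oseledets splitting. We do not assume fiber bunching.

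Some terminology is needed for the statements. Throughout, \emph{smooth} means $C^\infty$, and $f$ is a smooth transitive Anosov diffeomorphism of a closed connected manifold $M$. The measure $\mu$ is an ergodic, fully supported invariant probability with local product structure, such as an invariant volume or the equilibrium state of a H\"older potential. Every nonempty open invariant set is then dense and of full measure. A \emph{smooth cocycle} is a smooth automorphism $A$, covering $f$, of a vector bundle $V\to M$ of rank $d$.

By an \emph{algebraic group} we mean the real points of an algebraic subgroup of $\GL(d)$ defined over $\R$. For such a group $L$, an \emph{$L$-reduction} of $A$ is an invariant section of $\Fr(V)/L$, where $\Fr(V)$ is the frame bundle. A measurable $L$-reduction amounts to a measurable conjugacy from $A$ to a cocycle with values in $L$. Invariant flags and conformal structures are examples.

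\begin{thm}\label{thm:one_exponent}
Suppose that a smooth cocycle $A$ has a single Lyapunov exponent with respect to $\mu$. Then there is an open dense invariant set $U\subset M$ such that every measurable reduction of $A$ to an algebraic group agrees almost everywhere with a reduction that is smooth on $U$. In particular, over $U$ the cocycle has a smooth reduction to an amenable algebraic group.
\end{thm}

The theorem applies, for instance, to cocycles that are measurably conjugate into a unipotent group. Subsection \ref{subsec:example} shows that even then one cannot take $U=M$.

When there are several exponents, the Oseledets splitting is a measurable reduction that is usually far from smooth. The next result says that it is the only obstruction. The \emph{algebraic hull} of $A$ is a minimal algebraic group $H$ admitting a measurable reduction \cite[\S9.2]{Zim84}. The \emph{smooth hull} is a minimal algebraic group admitting a smooth reduction over some nonempty open invariant set; compare \cite{FL98}. Both are unique up to conjugacy, and the smooth hull does not depend on $\mu$. Fix a measurable framing of $V$ in which $A$ takes values in $H$. In this framing the Oseledets subspaces are constant. Let $\Lambda$ be the matrix that acts on each of them as multiplication by its Lyapunov exponent.

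\begin{thm}\label{thm:hull}
Let $A$ be any smooth cocycle. Its smooth hull has a representative $G\supset H$ such that the $G$-reduction given by the framing agrees almost everywhere with a smooth one on an open dense invariant set, and
\[
H=\{g\in G: g\Lambda=\Lambda g\}.
\]
\end{thm}

Since $H$ is always amenable, Theorem \ref{thm:hull} restricts the multiplicities of the exponents.

\begin{cor}\label{cor:simple}
The centralizer of $\Lambda$ in the smooth hull $G$ is amenable. In particular, the following hold for every $\mu$ as above.
\begin{enumerate}
\item If $G$ is not amenable, then $A$ has at least two Lyapunov exponents.
\item If $G$ contains $\SL(d,\R)$ or equals $\Sp(d,\R)$, then $A$ has $d$ distinct Lyapunov exponents.
\end{enumerate}
\end{cor}

One may take $A=Df$. Thus if $f$ has a multiple exponent for some equilibrium state, then on an open dense set it preserves a smooth geometric structure whose group is algebraic and does not contain $\SL(d,\R)$. Theorem \ref{thm:hull} also applies to measurable conjugacies.

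\begin{cor}\label{cor:cohomology}
Suppose that two smooth cocycles $A$ and $B$ are $\mu$-measurably cohomologous. Then over some open dense invariant set $U$ each has a smooth invariant flag, such that the direct sums of the successive quotients are smoothly cohomologous over $U$. In particular, $A^n(p)$ and $B^n(p)$ have the same characteristic polynomial whenever $f^np=p\in U$.
\end{cor}

The main new step is Theorem \ref{thm:between}, which fits a smooth subbundle between a subbundle that is smooth along unstable leaves and one that is smooth along stable leaves. The proof also uses Ledrappier's invariance principle \cite{Led86}, a linear form of the nonstationary normal forms of \cite{KS17,Mel19}, a discrete version of Journ\'e's lemma \cite{Jou88,NT07}, and an iteration of Nash--Moser type. It needs derivatives of all orders, and we prove no regularity result for cocycles that are only H\"older.

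\subsection{Related work on cocycles}

Our starting point is DeWitt's paper \cite{DeW23}, which discusses two questions. The first was emphasized by Butler \cite{But18}.

\begin{question}\label{q:cohomology}
Must measurably cohomologous cocycles be continuously cohomologous?
\end{question}

\begin{question}\label{q:reduction}
When does a measurable reduction imply a continuous one?
\end{question}

For fiber bunched H\"older cocycles with one exponent, Kalinin and Sadovskaya \cite{KS13} proved that invariant subbundles and conformal structures are continuous, and obtained a continuous amenable reduction. DeWitt asks whether their bunching hypothesis can be dropped. Without bunching, Butler \cite{But18} proved continuity of invariant conformal structures. For smooth cocycles, Theorem \ref{thm:one_exponent} and the example below show that the hypothesis can be dropped on an open dense set, but not on all of $M$.

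Positive answers to Question \ref{q:cohomology}, under assumptions of bunching and near conformality or for perturbations of constant cocycles, appear in \cite{Sad15,KSW21,KS23}. Pollicott and Walkden \cite[\S9]{PW01} found a smooth triangular cocycle that is measurably, but not continuously, cohomologous to its diagonal part. Corollary \ref{cor:cohomology} shows that over $U$ all failures come in this way from extensions.

Corollary \ref{cor:simple} is a version for smooth cocycles of the theorems of Guivarc'h--Raugi \cite{GR85} and Gol'dsheid--Margulis \cite{GM89} on random products. Related criteria for cocycles over random walks and group actions are in \cite{EM13,BF25}. The simplicity criteria over hyperbolic systems in \cite{BV04,AV07} need continuous holonomies. Without them, Viana \cite{Via08} showed that cocycles with a single exponent are exceptional, and Theorem \ref{thm:one_exponent} identifies the structure they carry. A model for comparing measurable and regular hulls through polynomial behavior along leaves is the work of Filip \cite{Fil16} and Eskin--Filip--Wright \cite{EFW18} on the Kontsevich--Zorich cocycle.

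\subsection{An example}\label{subsec:example}

The following example resembles the twisted cocycles that arise for substitutions \cite{BS20}. On $\R^2/2\pi\Z^2$ with Lebesgue measure, let $f(x,y)=(x+2y,2x+5y)$ and
\[
A(x,y)=\begin{bmatrix}1&0\\2\cos(x+3y)&1\end{bmatrix}\begin{bmatrix}1&2\cos(x+y)\\0&1\end{bmatrix},\qquad v(x,y)=\begin{bmatrix}\sin x\\ \sin y\end{bmatrix}.
\]
Two applications of $\sin(a+2b)=\sin a+2\cos(a+b)\sin b$ give $Av=v\circ f$. Away from its four zeros, $v$ is the first vector of a smooth framing of determinant one, in which $A$ is upper triangular and unipotent. On the other hand, $A(0,0)$ has trace $6$. So $A$ is not continuously conjugate into a unipotent group.

By \cite{But18}, $A$ is not a measurable coboundary, so its hull is the whole upper unipotent group. An amenable group containing this group fixes a probability measure on the projective line, and hence fixes the same line. A continuous reduction to an amenable algebraic group would therefore extend the line field $\R v$ continuously to the origin, which is impossible.

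After coding by a Markov partition, this example also shows that Theorem 1 of \cite{DeW23} cannot hold as stated in the version cited here. The proof there uses that $x\mapsto A(x)^{-1}$, taken over the same base map, preserves the same flag as $A$, and this need not be so. We use no result from that paper.

\section{Setting}

Fix an adapted metric and constants $0<\chi<\chi'$ such that $f$ contracts stable leaves by $e^{-\chi}$, $f^{-1}$ contracts unstable leaves by $e^{-\chi}$, and $\|Df^{\pm1}\|\le e^{\chi'}$. Let $D^s(x)$ and $D^u(x)$ be the unit discs about $x$ in the leaves $W^s(x)$ and $W^u(x)$. We scale the metric so that discs of radius $2$ lie in product boxes. We use the following standard facts about transitive Anosov diffeomorphisms; \cite{KH95} is a general reference.
\begin{itemize}
\item The leaves are uniformly smooth, their tangent planes vary continuously, and the holonomies are H\"older.
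\item The derivatives of $f^n$ along $D^s(x)$ of orders $1,\dots,r$ are at most $C_re^{-\chi n}$.
\item A nonempty open set meets all sufficiently large stable and unstable discs.
\end{itemize}

Local product structure means that in each product box $\mu$ is equivalent to a product measure. We call a subset of a stable leaf \emph{null} if the union of the unstable leaves through it is $\mu$-null, and symmetrically for unstable leaves. This defines ``almost everywhere'' on every leaf. The notion is preserved by $f$ and by holonomy, nonempty open subsets of leaves are not null, and Fubini's theorem holds.

Fix a Markov partition of small diameter; its boundary has measure zero. Let $\xi(x)\subset D^s(x)$ be the local stable set of $x$ in its rectangle, and let $m_x$ be the conditional measure on it. Then $f(\xi(x))\subset\xi(fx)$, and almost every $x$ is interior to $\xi(x)$. Put $\xi_n(x)=f^n(\xi(f^{-n}x))$.

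Invariant subbundles are measurable unless we say otherwise. We write $V_\lambda$ for an Oseledets subbundle, and $V_{<\lambda}$, $V_{\le\lambda}$, $V_{>\lambda}$ for the corresponding sums.

\begin{defn}
An invariant subbundle is \emph{$s$-smooth} if, on almost every stable leaf, it agrees almost everywhere with a smooth subbundle along that leaf. We define \emph{$u$-smooth} in the same way. It is \emph{generically smooth} if it agrees almost everywhere with a smooth subbundle over a nonempty open invariant set.
\end{defn}

The smooth versions are unique by full support. Both conditions may be checked locally. If an invariant subbundle has a smooth version on a stable disc about almost every point, then almost every $x$ returns infinitely often to a set where the radius of this disc is bounded below, and the preimages of these discs exhaust $W^s(x)$. Likewise, a smooth version on one open set spreads over the orbit of that set.

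Several sets below are defined by the existence of a smooth section with some Borel property. Such sets are analytic, hence $\mu$-measurable. We also use that if $\mu(X_n)\to1$, then almost every point lies in infinitely many $X_n$.

\section{Preliminaries on Cocycles}

Let $A$ be a smooth cocycle on $V$, and fix $K\ge0$ with $\|A^{\pm1}\|\le e^K$. The cocycle acts on sections by $(Ts)(fy)=A(y)s(y)$. We write $\|s\|_{r,x}$ for the $C^r$ norm of $s$ on $D^s(x)$. In the next estimate it is essential that the exponential rates do not get worse as $r$ grows.

\begin{lem}\label{lem:pullback}
For a smooth section $s$ on $D^s(x)$ and $n\ge0$, we have $\|T^{-n}s\|_{r,f^{-n}x}\le C_re^{Kn}\|s\|_{r,x}$. If the $k$-jet of $s$ at $x$ vanishes and $r>k$, then
\[
\|T^{-n}s\|_{r,f^{-n}x}\le C_re^{(K-(k+1)\chi)n}\|s\|_{r,x}.
\]
\end{lem}

\begin{proof}
We have $T^{-n}s(y)=A^n(y)^{-1}s(f^ny)$. Differentiating the factor $A(f^jy)^{-1}$ along the leaf gains $e^{-\chi j}$, which is summable. So $A^n(y)^{-1}$ has $C^r$ norm at most $C_re^{Kn}$. In the chain rule for $s\circ f^n$, the $j$th derivative of $s$ is multiplied by $O(e^{-j\chi n})$. If the $k$-jet vanishes and $j\le k$, that derivative is itself $O(e^{-(k+1-j)\chi n}\|s\|_{r,x})$ on the image of the disc.
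\end{proof}

For $R\in\R$, let $P_R(x)$ be the space of smooth sections $p$ on $W^s(x)$ such that
\[
\limsup_{n\to\infty}\tfrac1n\log\|T^np\|_{r,f^nx}\le R\quad\text{for all }r.
\]
Clearly $TP_R(x)=P_R(fx)$. This space depends only on the leaf, because for $y\in W^s(x)$ and large $n$ we have $f(D^s(f^ny))\subset D^s(f^{n+1}x)$. Its elements play the role of polynomials.

\begin{lem}\label{lem:polynomials}
For almost every $x$ the following hold.
\begin{enumerate}
\item $P_R(x)$ is finite dimensional and depends measurably on $x$. A nonzero element cannot vanish on a neighborhood of $x$.
\item $\{p(x):p\in P_R(x)\}=V_{\le R}(x)$.
\item If $R>0$, there are $r=r(R)$ and a measurable $C(x)$ such that for every smooth section $s$ on $D^s(x)$ some $p\in P_R(x)$ satisfies
\[
\|T^{-n}(s-p)\|_{0,f^{-n}x}\le C(x)e^{-Rn}\|s\|_{r,x}\quad\text{for all }n\ge0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
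Choose $k$ with $(k+1)\chi\ge K+|R|+1$. The operator $T$ induces a continuous cocycle on the bundle $J$ of $k$-jets of sections along stable leaves. Write $J=J_{\le R}\oplus J_{>R}$ by Oseledets' theorem. For a jet $a$ at $x$, let $q(a)$ be the polynomial section with that jet, in a uniformly smooth family of charts. The section $T^{-1}q(Ta)-q(a)$ has vanishing $k$-jet, so
\begin{equation}\label{eqn:telescope}
\|T^{-m}(T^{-1}q(Ta)-q(a))\|_{r,f^{-m}x}\le C_re^{-(|R|+1)m}|a|.
\end{equation}
For $a\in J_{\le R}(x)$ it follows that $p=\lim T^{-n}q(T^na)$ exists on all of $W^s(x)$, has jet $a$, and satisfies
\[
\|T^jp\|_{r,f^jx}\le C_r\sum_{n\ge j}e^{-(|R|+1)(n-j)}|T^na|.
\]
Thus $p\in P_R(x)$. Conversely, the jet of any $p\in P_R(x)$ lies in $J_{\le R}(x)$. If this jet vanishes, then Lemma \ref{lem:pullback} applied to $T^np$ gives $p=0$. So $P_R(x)\cong J_{\le R}(x)$, which proves (1). The equivariant surjection $J\to V$ maps Oseledets subspaces onto Oseledets subspaces, which proves (2).

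For (3), write the jet of $s$ as $a+b\in J_{\le R}\oplus J_{>R}$, and let $p$ extend $a$. Then $|T^{-j}b|\le C(x)e^{-Rj}\|s\|_{k,x}$, and $T^{-n}(s-p)$ equals
\[
T^{-n}(s-p-q(b))+\sum_{j=1}^nT^{-(n-j)}\big(T^{-1}q(T^{1-j}b)-q(T^{-j}b)\big)+q(T^{-n}b).
\]
Lemma \ref{lem:pullback} and \eqref{eqn:telescope} give the estimate with $r=k+1$.
\end{proof}

We will use the following theorem of Ledrappier.

\begin{lem}[{\cite{Led86}, see also \cite{AV10}}]\label{lem:ledrappier}
Let $B\colon M\to\GL(q,\R)$ be measurable, with $\log\|B^{\pm1}\|$ integrable and a single Lyapunov exponent. Let $\mc B$ be a $\sigma$-algebra whose iterates generate, and suppose that $f$ and $B$ are $\mc B$-measurable mod $0$. Then the disintegration of any invariant probability on $M\times\mathbb P(\R^q)$ that projects to $\mu$ is $\mc B$-measurable mod $0$.
\end{lem}

\begin{prop}\label{prop:invariance}
If $L\subset V_\lambda$ is an invariant subbundle, then $L\oplus V_{<\lambda}$ is $s$-smooth and $L\oplus V_{>\lambda}$ is $u$-smooth.
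\end{prop}

\begin{proof}
By symmetry we prove the first statement. Let $P'(x)$ consist of those $p\in P_\lambda(x)$ with $p(x)\in V_{<\lambda}(x)$. For $y\in W^s(x)$ and large $n$, the norms of $T^np$ at $f^nx$ and $f^ny$ differ by $O(e^{-\chi n}\|T^np\|_{1,f^nx})$. Hence $P'(x)$ depends only on the leaf. By Lemma \ref{lem:polynomials}, evaluation identifies $Q(x)=P_\lambda(x)/P'(x)$ with $V_{\le\lambda}(x)/V_{<\lambda}(x)\cong V_\lambda(x)$.

Give $Q(x)$ the quotient of the supremum norm on $\xi(x)$. Choose a basis, depending only on $\xi(x)$, in which this norm is uniformly comparable to the Euclidean norm. Then $T$ defines a matrix cocycle $B$ that is measurable for the $\sigma$-algebra $\mc B$ of sets saturated by $\xi$.

Because $f(\xi(x))\subset\xi(fx)$, the norm of $B^{-1}$ is bounded. The function $\log|\det B|$ is therefore bounded below. It is also measurably cohomologous to a bounded function, so it is integrable, by Birkhoff's theorem and recurrence. Hence $\log\|B\|$ is integrable. As $B$ is measurably conjugate to $A|V_\lambda$, recurrence also shows that its only exponent is $\lambda$.

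Apply Lemma \ref{lem:ledrappier} to an exterior power of $B$ and the Dirac masses determined by $L$. We find that the subspace of $Q(x)$ corresponding to $L(x)$ is almost everywhere constant on almost every $\xi(x)$. Its preimage in $P_\lambda(x)$ is a space of smooth sections whose values span $L\oplus V_{<\lambda}$ almost everywhere on $\xi(x)$, and in particular at a typical $x$. Choosing sections that form a basis at $x$ gives a smooth version near $x$.
\end{proof}

\section{Sketch of Proof}

The analytic content of the paper is the following result.

\begin{thm}\label{thm:between}
Let $F\subset F'$ be invariant subbundles of a smooth cocycle. If $F$ is $u$-smooth and $F'$ is $s$-smooth, then there is a generically smooth invariant subbundle $W$ with $F\subset W\subset F'$.
\end{thm}

We take for $W$ the smallest $s$-smooth invariant subbundle containing $F$, and proceed as follows.
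\begin{enumerate}
\item A smooth section along a stable leaf that nearly lies in an invariant subbundle is close to a smooth section that lies in it exactly (Section \ref{sec:approximate}).
\item We apply this to a cocycle that records the jets of $F$ along unstable leaves. This shows that $W$ is approximated to any order by smooth subbundles near a typical point, and hence that $W$ is also $u$-smooth (Section \ref{sec:across}).
\item We spread the approximation over finer and finer grids of leaves until it fills an open set (Section \ref{sec:open}).
\item Proposition \ref{prop:invariance} turns any measurable reduction into a pair $F\subset F'$, and Theorem \ref{thm:between} then gives Theorem \ref{thm:hull} (Section \ref{sec:reductions}).
\end{enumerate}

\section{Approximate Sections along Stable Leaves}\label{sec:approximate}

Let $N\subset V$ be an invariant subbundle. Let $N_s(y)$ be the space of values at $y$ of those smooth sections, defined near $y$ in $W^s(y)$, that lie in $N$ almost everywhere. This family is invariant, so its rank is almost everywhere equal to a constant. The rank is lower semicontinuous along leaves, so on a typical leaf it never exceeds that constant. Thus $N_s$ is a smooth subbundle along the leaf near a typical point. It is therefore the largest $s$-smooth invariant subbundle of $N$. We define $N_u$ similarly.

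\begin{lem}\label{lem:approximate}
Let $R>0$, and let $\Omega_n$ be sets with $\mu(\Omega_n)\to1$. There are $r=r(R)$ and sets $X_n$ with $\mu(X_n)\to1$ with the following property. If $x\in X_n$ and $s$ is a smooth section on $D^s(x)$, then at every interior point of $\xi_n(x)$,
\[
\dist(s,N_s)\le e^{(2K+1)n}\Big(\operatorname*{ess\,sup}_{\xi_n(x)\cap\Omega_n}\dist(s,N)+e^{-Rn}\|s\|_{r,x}\Big).
\]
\end{lem}

\begin{proof}
For typical $w$, let $P^0(w)\subset P_R(w)$ consist of the sections that lie in $N$ almost everywhere on $\xi(w)$. Let $[p]$ be the distance from $p$ to $P^0(w)$ in the supremum norm on $\xi(w)$. If $[p]=1$, then for some $c>0$ we have $\dist(p,N)>c$ on a set of $m_w$-measure greater than $c$. This persists, with a smaller $c$, for nearby $p$. The unit sphere of $P_R(w)/P^0(w)$ is compact, so there is $c(w)>0$ such that
\[
m_w\{\dist(p,N)\ge c(w)[p]\}>c(w)\quad\text{for all }p\in P_R(w).
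\]

Put $c_n=\max\{1/n,\mu(M\setminus\Omega_n)^{1/2}\}$. For $n\ge3$, let $X_n$ consist of the typical $x$ such that $C(x)\le n$ in Lemma \ref{lem:polynomials}(3) and $w=f^{-n}x$ satisfies
\[
c(w)\ge c_n,\qquad m_w(M\setminus f^{-n}\Omega_n)\le c_n.
\]
Markov's inequality gives $\mu(X_n)\to1$.

Let $x\in X_n$, and let $\epsilon$ denote the essential supremum in the statement. On $\xi(w)$, the section $T^{-n}s$ is within $ne^{-Rn}\|s\|_{r,x}$ of some $p\in P_R(w)$. The set where $\dist(p,N)\ge c(w)[p]$ meets $f^{-n}\Omega_n$ in positive measure, so
\[
[p]\le n\big(e^{Kn}\epsilon+ne^{-Rn}\|s\|_{r,x}\big).
\]
Hence $T^{-n}s$ is within $2n^2e^{Kn}(\epsilon+e^{-Rn}\|s\|_{r,x})$ of an element of $P^0(w)$. Now apply $T^n$ and use $2n^2\le e^n$.
\end{proof}

\section{Smoothness across Stable Leaves}\label{sec:across}

In this section $F$ is a $u$-smooth invariant subbundle. We replace it by its smooth version on almost every unstable leaf, so that it is defined almost everywhere on \emph{every} stable leaf. An \emph{annihilator} is a smooth section $\eta$ of $V^*$ on a stable disc such that $\eta|F=0$ almost everywhere. Define $W$ by $W^\perp=(F^\perp)_s$. This is the smallest $s$-smooth invariant subbundle containing $F$.

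\begin{prop}\label{prop:jets}
For every $\ell$ there are an integer $r$ and sets $Y_\delta$, with $\mu(Y_\delta)\to1$ as $\delta\to0$, such that the following holds for almost every $x$. There are smooth sections $S_i$ of $V$ on a neighborhood of $x$ in $M$ whose values at $x$ form a basis of $W(x)$, and which satisfy
\[
|\pair{\eta(x'),S_i(x')}|\le C(x)\delta^\ell\|\eta\|_{r,x'}
\]
whenever $\delta$ is sufficiently small, $x\in Y_\delta$, $d(x,x')\le\delta$, and $\eta$ is an annihilator on $D^s(x')$.
\end{prop}

The idea is as follows. An annihilator on the leaf of $x'$ gives an approximate linear relation, with smooth coefficients, among the unstable jets of $F$ at points of the leaf of $x$. These jets vary only measurably along that leaf. Lemma \ref{lem:approximate} shows that the relation also holds for the smallest $s$-smooth bundle containing them. A smooth section of that bundle then serves as the Taylor series of $S_i$ in the unstable direction. We use an exterior power to express the jets without reference to a chart.

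\begin{proof}
Use a uniformly smooth family of charts $(t,z)$, centered at $x$, in which the local stable leaf of $x$ is $\{z=0\}$ and the $z$-plane is tangent to $W^u(x)$. Trivialize $V$ there. Unstable leaves are graphs $t=h(z)$, and the stable leaf of $x'$ is a graph $z=\gamma(t)$. By H\"older continuity of holonomy and interpolation, there is $\alpha\in(0,1)$, depending only on $f$, such that
\[
\|\gamma\|_{C^j}\le C_j\sigma\quad\text{for all }j,\qquad\text{where }\sigma=\delta^\alpha.
\]
Fix $k$ with $\alpha k/2\ge\ell$.

\emph{Step 1: a cocycle of jets.} Let $\mc O_y$ be the space of $k$-jets at $y$ of functions on $W^u(y)$, and let $q$ be its dimension. Let $J^k$ denote $k$-jets on $M$. The bundle
\[
\mc V=J^kV^*\otimes\textstyle\bigwedge^{q-1}J^k\R
\]
carries a smooth cocycle induced by $A$ and $f$. A smooth section $v$ of $F$ on $D^u(y)$ defines a linear map
\[
\Theta_v\colon\mc V_y\to\textstyle\bigwedge^q\mc O_y,\qquad \zeta\otimes(g_2\wedge\dots\wedge g_q)\mapsto\pair{\zeta,v}\wedge g_2\wedge\dots\wedge g_q,
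\]
where all functions are restricted to $W^u(y)$. Let $\mc N(y)$ be the common kernel of the $\Theta_v$. This is an invariant subbundle. There is a finite measurable function $c$ such that
\[
\dist(e,\mc N(y))\le c(y)\sup\{|\Theta_v(e)|:\|v\|_{C^{k+1}}\le1\}\quad\text{for all }e\in\mc V_y.
\]
Put $\Omega_n=\{c\le n\}$.

At a point $y=(t,0)$, the monomials $z^\beta$ with $|\beta|\le k$ form a basis of $\mc O_y$, which identifies $\bigwedge^q\mc O_y$ with $\R$. Let $e_\beta\in\bigwedge^{q-1}J^k_y\R$ be the wedge product of all these monomials except $z^\beta$. We choose its sign so that
\[
\Theta_v(j^k\zeta\otimes e_\beta)=[z^\beta]\pair{\zeta,v},
\]
where $[z^\beta]$ denotes a Taylor coefficient along $W^u(y)$. We regard functions of $t$ as functions on the chart that do not depend on $z$. For an annihilator $\eta$ on the leaf of $x'$, parametrized by $t$, define a smooth section of $\mc V$ along $\{z=0\}$ by
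\[
E(\eta)=\sum_{|\beta|\le k}j^k(\eta\gamma^\beta)\otimes e_\beta .
\]

\emph{Step 2: $E(\eta)$ nearly lies in $\mc N$.} The computation is a truncated form of the Lagrange--Good inversion formula \cite{Goo60}. Let $t=h(z)$ be the unstable leaf of $y$, and put $\phi=\gamma\circ h$ and $g(z)=\pair{\eta(h(z)),v(z)}$. Then
\[
\Theta_v(E(\eta))=\sum_{|\beta|\le k}[z^\beta](g\phi^\beta).
\]
The map $\phi$ is a contraction. Its fixed point $z_*$ corresponds to the intersection of $W^u(y)$ with the leaf of $x'$, so $g(z_*)=0$ for almost every $y$. Since $z-\phi(z)$ equals $z-z_*$ times a matrix close to the identity, we can write $g=\sum_i(z_i-\phi_i)g_i$ with $\|g_i\|_{C^k}\le C\|g\|_{C^{k+1}}$. We have
\[
\sum_{|\beta|\le k}[z^\beta](z_ig_i\phi^\beta)=\sum_{|\beta|\le k-1}[z^\beta](\phi_ig_i\phi^\beta),
\]
and therefore
\[
\Theta_v(E(\eta))=-\sum_i\sum_{|\beta|=k}[z^\beta](g_i\phi_i\phi^\beta)=O(\sigma^{k+1}\|g\|_{C^{k+1}}).
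\]
So $\dist(E(\eta),\mc N)\le Cn\sigma^{k+1}\|\eta\|_{k+1,x'}$ almost everywhere on $\Omega_n$ near $x$.

Let $K_1$ be the constant $2K+1$ for the cocycle $\mc V$. Choose $\theta>0$ with $\theta\max\{K_1,\chi'\}<\alpha/2$, and put
\[
n=\lceil\theta\log(1/\delta)\rceil,\qquad R=\alpha(k+1)/\theta,\qquad\tau=\sigma^{1/2}.
\]
Let $X_n$ be given by Lemma \ref{lem:approximate} for $\mc N$, $R$ and $\Omega_n$. Let $Y_\delta$ consist of those $x\in X_n$ for which $f^{-n}x$ is at distance at least $1/n$ from the boundary of $\xi(f^{-n}x)$. Then $\mu(Y_\delta)\to1$. For $x\in Y_\delta$ and small $\delta$, the interior of $\xi_n(x)$ contains $\{|t|\le\tau\}$, and $ne^{K_1n}\le\sigma^{-1}$. We multiply $E(\eta)$ by a fixed cutoff function and apply the lemma. For a suitable $r\ge3k$ this gives
\begin{equation}\label{eqn:near_hull}
\dist(E(\eta),\mc N_s)\le C\sigma^k\|\eta\|_{r,x'}\qquad\text{on }\{|t|\le\tau\}.
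\end{equation}

\emph{Step 3: construction of the sections.} Let $\Psi$ be a smooth section of $\mc N_s^\perp\subset\mc V^*$ along the leaf near $x$. Then $\mc D_\beta\zeta=\pair{\Psi,j^k\zeta\otimes e_\beta}$ is a differential operator in $t$, of order at most $k$, from $V^*$-valued functions to scalar functions. Using its formal adjoint, define
\[
S(t,z)=\sum_{|\beta|\le k}z^\beta\,(\mc D_\beta^*1)(t).
\]
This is a smooth section of $V$ near $x$, and it does not depend on $\delta$, $x'$ or $\eta$.

Consider the scalar differential operator
\[
\rho\mapsto\pair{\Psi,E(\rho\eta)}=\sum_\beta\mc D_\beta(\rho\eta\gamma^\beta)=\sum_{|\nu|\le k}a_\nu\partial^\nu\rho .
\]
Applying its adjoint to the constant function $1$ gives
\[
\pair{\eta(t),S(t,\gamma(t))}=\sum_{|\nu|\le k}(-\partial)^\nu a_\nu(t).
\]
Every $\rho\eta$ is again an annihilator. Taking $\rho=(t-t_0)^\nu/\nu!$ in \eqref{eqn:near_hull} shows that $|a_\nu(t_0)|\le C(x)\sigma^k\|\eta\|_{r,x'}$ for $|t_0|\le\tau$. Also $\|a_\nu\|_{C^{2k}}\le C(x)\|\eta\|_{r,x'}$. By interpolation on the ball of radius $\tau$, the derivatives of $a_\nu$ of order at most $k$ are bounded there by
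\[
C(x)(\tau^{-k}\sigma^k+\tau^k)\|\eta\|_{r,x'}\le 2C(x)\delta^\ell\|\eta\|_{r,x'}.
\]
The $t$-coordinate of $x'$ lies in this ball, so $S$ satisfies the required estimate.

\emph{Step 4: $S(x)$ can be any vector of $W(x)$.} We have $\Theta_v(j^k\zeta\otimes e_0)=\pair{\zeta(y),v(y)}$. So the elements $j^k\zeta\otimes e_0$ with $\zeta(y)=0$ form a smooth subbundle of $\mc N$ along the leaf, and hence lie in $\mc N_s$. Thus $\mc D_0$ has order zero, and $\pair{\zeta,S(t,0)}=\pair{\Psi,\zeta\otimes e_0}$. The possible values of $S(x)$ therefore form the space $\mc Y(x)^\perp$, where
\[
\mc Y(y)=\{\zeta\in V_y^*:\zeta\otimes e_0\in\mc N_s(y)\}.
\]

The space $\mc Y(y)$ does not depend on the chart. Indeed, let $(t',z')$ be another chart in which the stable leaf is $\{z'=0\}$. On an unstable leaf, the monomials of positive degree in $z'$ are expressed in terms of those in $z$ by a block triangular matrix. Its diagonal blocks are the symmetric powers of $\partial z'/\partial z$ at $y$. Hence $e_0'-\kappa e_0$ restricts to zero on the unstable leaf, where $\kappa$ is a power of $\det(\partial z'/\partial z)$. The function $\kappa$ is smooth and nonvanishing along the stable leaf. So $\zeta\otimes(e_0'-\kappa e_0)$ lies in $\mc N_s$, and the two charts give the same space.

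As $f$ carries such charts to such charts, $\mc Y$ is invariant, and its rank is almost everywhere constant. Along a typical leaf, $\mc Y$ is the kernel of a smooth bundle map, so its rank is upper semicontinuous. The set where the rank is below the typical value is open and null, hence empty. Thus $\mc Y$ is a smooth subbundle along the leaf near a typical $x$. It annihilates $F$ almost everywhere, so $\mc Y(x)\subset W(x)^\perp$. Hence $\mc Y(x)^\perp\supset W(x)$, as required.
\end{proof}

\begin{prop}\label{prop:both}
The subbundle $W$ is $u$-smooth.
\end{prop}

\begin{proof}
Choose $\ell$ and $R$ with $\ell\chi>2K+2$ and $R>2K+2$. Let $r$, $Y_\delta$ and $S_i$ be given by Proposition \ref{prop:jets}. Let $\Omega_n$ be the set of $x'$ such that $W(x')^\perp$ has an orthonormal basis of values of annihilators with $\|\eta\|_{r,x'}\le n$. Then $\mu(\Omega_n)\to1$.

Apply Lemma \ref{lem:approximate} to $f^{-1}$ and $N=W$, obtaining sets $X_n$. The unstable analog of $\xi_n(x)$ lies within $\delta=e^{-\chi n}$ of $x$. Almost every $x$ lies in $X_n\cap Y_{e^{-\chi n}}$ for infinitely many $n$. For these $n$, after cutting off $S_i$ away from $x$, we get
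\[
\dist(S_i(x),W_u(x))\le C(x)e^{(2K+1)n}\big(ne^{-\ell\chi n}+e^{-Rn}\big).
\]
The right side tends to zero. Hence $W=W_u$ almost everywhere.
\end{proof}

\section{Smoothness on an Open Set}\label{sec:open}

Theorem \ref{thm:between} follows from Proposition \ref{prop:both} and the next result.

\begin{prop}\label{prop:open}
An invariant subbundle $W$ that is both $s$-smooth and $u$-smooth is generically smooth.
\end{prop}

Journ\'e's lemma does not apply directly, because the derivatives of $W$ along leaves need not be bounded; this happens in Subsection \ref{subsec:example}. What we do have is a polynomial bound on a dense family of leaves, with an exponent that does not depend on the number of derivatives.

\begin{lem}\label{lem:good_leaves}
There are constants $a_0$ and $C_i$ with the following property. For small $\delta$, every unstable disc of radius $\delta$ contains a non-null set of points $y$ such that, on the stable disc of radius $2$ about $y$, $W$ is the image of a smooth field of projections $\Pi$ with
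\[
\|\Pi\|_{C^i}\le C_i\delta^{-a_0}\quad\text{for all }i.
\]
The same holds with stable and unstable exchanged.
\end{lem}

\begin{proof}
Choose a set $\Omega$ of positive measure such that, for each $i$, the orthogonal projection onto $W$ has uniformly bounded $C^i$ norm on the discs $D^s(y_1)$, $y_1\in\Omega$. Every sufficiently large unstable disc crosses a small product box about a point in the support of $\mu|\Omega$. So for $m=\chi^{-1}\log(1/\delta)+O(1)$, the given disc contains a non-null set of $y$ such that $f^my$ lies within stable distance $1/2$ of some $y_1\in\Omega$. The stable disc of radius $2$ about $y$ is mapped into $D^s(y_1)$. Pull back the orthogonal projection by $A^m$. As in Lemma \ref{lem:pullback}, the result has $C^i$ norm at most $C_i'e^{2Km}$.
\end{proof}

We will work in a chart that has been magnified by a large factor. Magnification only flattens the leaves, so no constant below depends on the factor. Let $B_\rho$ be the ball of radius $\rho$ about the origin. A \emph{$\delta$-grid} is a family of local stable and unstable leaves such that every unstable disc of radius $\delta$ meets one of its stable leaves, and vice versa. Its \emph{nodes} are the points where its leaves cross.

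We use the interpolation inequalities between $C^r$ norms, and Moser's estimate $\|\Phi\circ u\|_{C^r}\le C(1+\|u\|_{C^r})$ for a fixed smooth $\Phi$ and $u$ with values in a fixed compact set; see \cite[II.2.2]{Ham82}. We also use that if $|u|\le\epsilon$ on a $\delta$-dense subset of a disc of radius at least $C_r\delta$, then
\begin{equation}\label{eqn:dense}
|u|\le C_r(\epsilon+\delta^r\|u\|_{C^r})
\end{equation}
on the disc. To see this, compare $u$ with its Taylor polynomial of degree $r-1$ on a disc of radius $C_r\delta$. Such a polynomial is controlled by its values on the $\delta$-dense subset.

The next lemma adapts Journ\'e's argument to a grid.

\begin{lem}\label{lem:journe}
For $r\ge2$ there is $C$ with the following property. Let $1\le\rho\le4$, $0<\kappa<1$ and $\delta\le\kappa/C$. Suppose that $\varphi$ is a function on the union of the leaves of a $\delta$-grid in $B_\rho$, with $C^r$ norm at most $b$ on each leaf. Then there is a smooth function $g$ on $B_{\rho-\kappa}$ with
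\[
\|g\|_{C^r}\le C\kappa^{-r}b\,\delta^{-1/2},\qquad|g-\varphi|\le C\kappa^{-r}b\,\delta^{r-1/2}\ \text{ at the nodes}.
\]
\end{lem}

\begin{proof}
We first claim that there are $\theta\in(0,1/2)$, $\epsilon_0>0$ and $C_1$ with the following property. Let $\epsilon\le\epsilon_0$ and $\delta\le\epsilon_0\epsilon$. Suppose that $\psi$ has $C^r$ norm at most $\epsilon_0\epsilon^{-r}$ on the leaves of the grid in $B(y,\epsilon)$, and that $|\psi|\le1$ at the nodes. Then some polynomial $P$ of degree less than $r$ satisfies $|P|\le C_1$ on $B(y,\epsilon)$ and $|\psi-P|\le\theta^{r-1/2}$ at the nodes in $B(y,\theta\epsilon)$.

To see this, take a sequence of such data with $\epsilon_0\to0$, and rescale $B(y,\epsilon)$ to the unit ball. Along a subsequence, the leaves converge to two transverse families of parallel planes, and the nodes become dense. Parametrize the leaves as graphs over the tangent planes at $y$. Then the $r$th derivatives of $\psi$ along leaves tend to zero. So in a fixed neighborhood of the center, $\psi$ is on each leaf within $o(1)$ of a polynomial of degree less than $r$. The coefficients are bounded, because the polynomial is bounded at the nodes.

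Any two nodes near the center are joined, through a third node, by two pieces of leaves. So $\psi$ is uniformly Lipschitz on the nodes up to an error $o(1)$. A subsequence therefore converges uniformly to a function that is a polynomial of degree less than $r$ on each plane of both families. Such a function is a polynomial of degree at most $2r-2$, with coefficients bounded in terms of $r$ and $f$. On the ball of radius $\theta$ it differs from its Taylor polynomial of degree $r-1$ by at most $C\theta^r$. If we fix $\theta$ with $C\theta^r<\frac12\theta^{r-1/2}$, the claim follows by contradiction.

Now fix $y\in B_{\rho-\kappa/2}$. Put $\epsilon_i=c\kappa\theta^i$, with $c$ small, and $D=b\epsilon_1^{-r}$. We construct polynomials $P_i$ of degree less than $r$, starting from $P_1=0$, with $|\varphi-P_i|\le D\epsilon_i^{r-1/2}$ at the nodes in $B(y,\epsilon_i)$. Given $P_i$, apply the claim to $\psi=(\varphi-P_i)/(D\epsilon_i^{r-1/2})$ and set $P_{i+1}=P_i+D\epsilon_i^{r-1/2}P$. The coefficients of degree $j\le r-1$ change by $O(D\epsilon_i^{r-1/2-j})$, which is summable, so all coefficients remain $O(D)$. Hence $\psi$ has leafwise norm $O(\epsilon_i^{1/2-r})$, and the claim does apply if $c$ is small.

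We stop at the last $i$ with $\epsilon_i\ge C_0\delta$, where $C_0$ is large. This gives a polynomial $P_y$ with $|\varphi-P_y|\le CD\delta^{r-1/2}$ at the nodes in $B(y,C_0\delta)$. If $|y-y'|\le C_0\delta/2$, then $|P_y-P_{y'}|\le CD\delta^{r-1/2}$ on all of $B(y,C_0\delta/2)$, by \eqref{eqn:dense} for polynomials. Gluing the $P_y$ with a partition of unity at scale $C_0\delta/4$ gives $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:open}]
Let $a\ge\max\{1,2a_0\}$ be an integer, and put $r=24a+40$. Apply Proposition \ref{prop:jets} with $F=W$ and $\ell=3a+3$. Fix a typical point $x$ that lies in $Y_\delta$ for arbitrarily small $\delta$. Trivialize $V$ near $x$ so that $W(x)=\R^w\times\{0\}$. For a $(d-w)\times w$ matrix function $g$, write
\[
\Gamma(g)=\begin{bmatrix}\Id\\ g\end{bmatrix},
\]
and let $\dist(\Gamma(g),W)$ be the largest distance from a column to $W$. After multiplying on the right by a smooth invertible matrix, the sections $S_i$ become the columns of some $\Gamma(g_0)$ with $g_0(x)=0$.

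\emph{The grids.} Take a small $\delta_0$ with $x\in Y_{\delta_0}$. Magnify a chart at $x$ by a fixed multiple of $1/\delta_0$, so that $B_4$ lies within distance $\delta_0$ of $x$. Put $\delta_j=\delta_0^{2^j}$. Since $\delta_0\delta_j\ge\delta_j^2$, Lemma \ref{lem:good_leaves} provides an increasing sequence of countable $\delta_j$-grids $\mc G_j$ in the magnified chart, such that on each leaf of $\mc G_j$ the bundle $W$ is the image of a projection with
\[
\|\Pi\|_{C^i}\le C_i\delta_j^{-a}\quad\text{for all }i.
\]
The bundle $W$ has one version along stable leaves and another along unstable leaves. We choose the stable leaves first, so that the two versions agree almost everywhere on each of them. There is a non-null set of choices for each unstable leaf, so we can then arrange that the versions agree at every node.

\emph{The induction.} Consider the following conditions on a smooth function $g_j$ on $B_{2+2^{-j}}$:
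\begin{equation}\label{eqn:induction}
|g_j|\le3,\qquad\|g_j\|_{C^r}\le\delta_j^{-r/3},\qquad\dist(\Gamma(g_j),W)\le\delta_j^{a+2}\ \text{ on the leaves of }\mc G_j.
\end{equation}
We write $\lesssim$ for an inequality that holds up to a factor $C^{j+1}$, where $C$ depends on $r$ and $x$ but not on $j$ or $\delta_0$. Each estimate below shrinks the ball by a small multiple of $2^{-j}$, and the resulting loss is a factor of this kind. Such a factor is less than $\delta_j^{-1/2}$ for all $j$ if $\delta_0$ is small, and for large $j$ in any case.

The function $g_0$ satisfies \eqref{eqn:induction}. Indeed, $\|g_0\|_{C^r}\le C(x)$ and $|g_0|\le1/2$. On the stable leaves of $\mc G_0$ the rows of $\Id-\Pi$ are annihilators, so $\dist(\Gamma(g_0),W)\lesssim\delta_0^{\ell-a}$ there. On an unstable leaf of $\mc G_0$, apply \eqref{eqn:dense} to $(\Id-\Pi)\Gamma(g_0)$. This bounds the distance by a constant times $\delta_0^{\ell-2a}+\delta_0^{r-a}$, which suffices.

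Suppose that $g_j$ satisfies \eqref{eqn:induction}, and write $\delta=\delta_j$. On a leaf of $\mc G_j$, the columns of $\Pi\Gamma(g_j)$ lie in $W$, and
\[
|\Pi\Gamma(g_j)-\Gamma(g_j)|\lesssim\delta^2,\qquad\|\Pi\Gamma(g_j)\|_{C^r}\lesssim\delta^{-a-r/3}.
\]
Multiplying by the inverse of the upper block, we see that $W$ is spanned on these leaves by $\Gamma(\varphi)$, where $|\varphi-g_j|\lesssim\delta^2$. Moser's estimate gives $\|\varphi\|_{C^r}\lesssim\delta^{-a-r/3}$ along each leaf. Lemma \ref{lem:journe} now provides $g_{j+1}$ with
\[
\|g_{j+1}\|_{C^r}\lesssim\delta^{-a-r/3-1/2},\qquad|g_{j+1}-\varphi|\lesssim\delta^{2r/3-a-1/2}\ \text{ at the nodes of }\mc G_j.
\]
In particular, $\|g_{j+1}\|_{C^r}\le\delta^{-2r/3}=\delta_{j+1}^{-r/3}$.

Next we apply \eqref{eqn:dense} to $(\Id-\Pi)\Gamma(g_{j+1})$, first on the leaves of $\mc G_j$. This gives
\[
\dist(\Gamma(g_{j+1}),W)\lesssim\delta^{2r/3-2a-1/2}
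\]
at all points of those leaves. A leaf of $\mc G_{j+1}$ crosses them in a $\delta$-dense set, and its projection has $C^r$ norm $\lesssim\delta^{-2a}$. A second application of \eqref{eqn:dense} gives
\begin{equation}\label{eqn:improved}
\dist(\Gamma(g_{j+1}),W)\le\delta^{2r/3-4a-1}\le\delta_{j+1}^{r/4}\quad\text{on the leaves of }\mc G_{j+1}.
\end{equation}
Finally, $|g_{j+1}-g_j|\lesssim\delta^2$ at the nodes, and hence everywhere by \eqref{eqn:dense}. These increments sum to less than $1/2$, so \eqref{eqn:induction} holds for $j+1$.

\emph{Convergence.} After the first step, \eqref{eqn:improved} improves the last estimate to $|g_{j+1}-g_j|\lesssim\delta_j^{r/4}$. We also have $\|g_{j+1}-g_j\|_{C^r}\le2\delta_j^{-2r/3}$. Interpolation gives
\[
\|g_{j+1}-g_j\|_{C^{r/4}}\lesssim\delta_j^{r/48}.
\]
So $g_j$ converges on $B_2$ to a function $g$ of class $C^{r/4}$ with $|g|\le1$, and $\Gamma(g)$ spans $W$ on every leaf of every grid. On almost every unstable leaf, the smooth version of $W$ therefore agrees with the span of $\Gamma(g)$ at all crossings with the stable leaves of the grids. These crossings are dense. Hence $\Gamma(g)$ spans $W$ almost everywhere in $B_2$.

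It remains to show that $g$ is smooth on $B_1$. Let $r'\ge r$ be any multiple of $4$. Smooth $g$ at scale $\delta_j^{1/4}$, using a kernel with vanishing moments up to order $r/4$. On $B_{3/2}$ the result has $C^{r'}$ norm $O(\delta_j^{-r'/4})$, and it differs from $g$ by $O(\delta_j^{r/16})$. Since $r/16>a+2$, for large $j$ it satisfies \eqref{eqn:induction} with $r'$ in place of $r$. Starting from this $j$, run the induction again on the balls $B_{1+2^{-j}}$. The limit is again $g$, so $g$ is of class $C^{r'/4}$ on $B_1$.
\end{proof}

\section{Measurable Reductions and Smooth Reductions}\label{sec:reductions}

Fix a measurable framing in which $A$ takes values in its algebraic hull $H$. A rational representation $E$ of $\GL(d,\R)$ gives an associated smooth cocycle, and the framing identifies its fibers with $E$. We use three standard facts.
\begin{itemize}
\item The invariant subbundles of this cocycle are exactly the constant $H$-invariant subspaces of $E$. This follows from the minimality of $H$ and the cocycle reduction lemma \cite[5.2.11]{Zim84}.
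\item Every algebraic group is the stabilizer of a line in some $E$ (Chevalley's theorem).
\item The group $H$ is amenable \cite[9.2.3]{Zim84}.
\end{itemize}
By the first fact, the Oseledets subspaces are constant and $H$ commutes with $\Lambda$. Oseledets splittings are compatible with tensor operations, so the Oseledets subspaces of $E$ are the eigenspaces $E_\lambda$ of $\Lambda$. By ergodicity, an $H$-invariant line lies in a single $E_\lambda$. Chevalley's theorem then shows that $\exp(t\Lambda)\in H$ for all $t$.

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Let $G$ be the group of all matrices that preserve every subspace, in every $E$, that defines a generically smooth invariant subbundle. It is algebraic and contains $H$.

We first check that $G$ is the smooth hull. By the Noetherian property, finitely many of these subspaces define $G$. They give a point in a product of Grassmannians, whose orbit $O\cong\GL(d,\R)/G$ is locally closed. The corresponding subbundles give a smooth section over an open invariant set. This section takes values in $O$ almost everywhere, and hence in $\overline O$ everywhere. So it takes values in $O$ on an open invariant set $U$ of full measure, and it is a smooth $G$-reduction over $U$. Conversely, suppose that an $L$-reduction is smooth on a nonempty open invariant set. A line with stabilizer $L$ then gives a generically smooth line bundle. In our framing this is a constant line, whose stabilizer is conjugate to $L$ and contains $G$.

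Now let $I\subset E$ be a line with stabilizer $H$, and suppose $I\subset E_\lambda$. By Proposition \ref{prop:invariance},
\[
I^+=I\oplus E_{>\lambda}\ \text{ is $u$-smooth},\qquad I^-=I\oplus E_{<\lambda}\ \text{ is $s$-smooth}.
\]
Let $m^\pm=\dim I^\pm$. In the representation $\bigwedge^{m^+}E$, consider
\[
F=\textstyle\bigwedge^{m^+}I^+,\qquad F'=\big\{\omega:\omega\wedge\bigwedge^{m^-}I^-=0\big\}.
\]
Then $F$ is $u$-smooth and $F'$ is $s$-smooth. Also $F\subset F'$, because $I^+\cap I^-\ne0$. Theorem \ref{thm:between} gives a generically smooth $W$ between them, and $G$ preserves $W$. Hence $gF\subset F'$ for every $g\in G$. In other words,
\[
gI^+\cap I^-\ne0\quad\text{for all }g\in G.
\]
If $g\in G$ commutes with $\Lambda$, then $gI^+=gI\oplus E_{>\lambda}$ with $gI\subset E_\lambda$, so $gI^+\cap I^-=gI\cap I$. Thus $gI=I$, and $g\in H$. We have already noted the reverse inclusion.
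\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one_exponent}]
Here $\Lambda$ is scalar, so $H=G$, and the $H$-reduction is smooth on $U$. In particular $G$ is amenable. Any measurable $L$-reduction is determined by an invariant line bundle, that is, by an $H$-invariant line in some $E$. This line is constant in the smooth local $G$-framings over $U$. So the $L$-reduction is smooth on $U$.
\end{proof}

\begin{rem}
Suppose that $A$ is measurably conjugate into a block triangular algebraic group with compact diagonal blocks. Then the eigenvalues of $\exp(\Lambda)\in H$ have modulus one, so $\Lambda=0$ and Theorem \ref{thm:one_exponent} applies. After multiplying $A$ by a constant, this covers all the Zimmer blocks of \cite{DeW23}.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
The centralizer is $H$, which is amenable. If there is a single exponent, it equals $G$, which proves (1). If $G\supset\SL(d,\R)$, an exponent of multiplicity $m\ge2$ puts a copy of $\SL(m,\R)$ in the centralizer, which is impossible. If $G=\Sp(d,\R)$, then $\Lambda$ lies in its Lie algebra. The centralizer is a product of groups $\GL(m_i,\R)$, one for each positive exponent, and a group $\Sp(m_0,\R)$, where $m_0$ is the multiplicity of zero. Amenability forces $m_i=1$ and $m_0=0$.
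\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cohomology}]
Apply Theorem \ref{thm:hull} to $A\oplus B$. The two summands give $G$-invariant subspaces $E_1$ and $E_2$. The graph of the conjugacy is an invariant subbundle, so $E_1\cong E_2$ as representations of $H$. We show that their characters agree on all of $G$.

First, $H$ meets every Zariski component of $G$. Let $L=G^\circ H$. Dividing the smooth $G$-reduction by $L$ gives a finite covering $\widetilde U\to U$. On it the cocycle induces a lift of $f$ that preserves the lift of $\mu$, and our framing gives a measurable invariant section. Take a product box in $U$. Since $U$ is invariant, the lifts of its stable and unstable plaques are contracted in forward and backward time respectively. By Hopf's argument, an invariant function on $\widetilde U$ is almost everywhere constant on each sheet over the box. Applied to the indicator function of the section, this shows that the $L$-reduction is generically smooth. Hence $L=G$.

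Next, let $h\in H$ and $h_t=h\exp(t\Lambda)$. The Lie algebra $\mathfrak h$ is the kernel of $\operatorname{ad}\Lambda$ on $\mathfrak g$. For large $t$, the operator $\operatorname{Ad}(h_t)$ has no eigenvalue $1$ on the other eigenspaces of $\operatorname{ad}\Lambda$. So the map $G\times H\to G$ given by $(g,h')\mapsto gh'g^{-1}$ is a submersion at $(\Id,h_t)$. The conjugates of $H$ therefore contain an open subset of each Zariski component of $G$, and so they are Zariski dense.

It follows that $E_1$ and $E_2$ have the same character on $G$, and hence the same composition factors. Through the smooth $G$-reduction, composition series of $E_1$ and $E_2$ give smooth invariant flags over $U$. An isomorphism between the sums of the factors gives the required smooth conjugacy.
\end{proof}

\end{document}
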